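# Independence and the small index property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the automorphism group of every countable homogeneous structure with a local stationary weak independence relation has the small index property and automatic continuity. No extension property for partial automorphisms is needed. This settles the small index property for the random tournament, the ordered random graph, and Hrushovski's generic structures with free amalgamation, including the irrational and the ω-categorical ones. We also prove Lascar's conjecture on subgroups of small index for all ω-stable theories and all ω-categorical simple theories.

## 1. Introduction

A Polish group has the *small index property* (SIP) if every subgroup of index $<2^{\aleph_0}$ is open. It has *automatic continuity* (AC) if every homomorphism from it to a separable topological group is continuous.

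### Previous results

The SIP was proved for $\mathrm{Sym}(\omega)$ in [DNT] and for $\mathrm{Aut}(\mathbb Q,<)$ by Truss [Tr]. Rosendal and Solecki proved AC for $\mathrm{Aut}(\mathbb Q,<)$ [RS]. These proofs use automorphisms with disjoint supports, which many structures lack.

The main general method is that of ample generics, due to Hodges, Hodkinson, Lascar and Shelah [HHLS] and Kechris and Rosendal [KR]. It covers ω-stable ω-categorical structures, the random graph, and free homogeneous structures in finite relational languages [SS]. It usually rests on the extension property for partial automorphisms (EPPA). EPPA fails for linearly ordered structures and for Hrushovski's constructions. For tournaments it is a problem of Herwig and Lascar [HL], and the SIP of the random tournament is recorded as unknown in [La2].

Two results without EPPA are closest to this paper.

* Ghadernezhad [Gh] proved the SIP for the ab-initio generic graphs with predimension $m|A|-|R(A)|$, where $m\ge2$ is an integer. He asked about other rational coefficients, irrational coefficients, and the simple ω-categorical generics (Questions 5.4 and 5.5).
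* Lupini [Lu] recently obtained the SIP, AC and strong boundedness for the random poset. I know that preprint only through [XY], and cannot compare the methods.

The SIP can fail for countable saturated structures, because of Galois groups. Let $\mathrm{Autf}_A(M)$ be the group generated by the pointwise stabilisers of the elementary submodels of $M$ containing $A$, and put $\mathrm{Autf}(M)=\mathrm{Autf}_\emptyset(M)$. In his 2002 ICM address Lascar stated the following.

**Lascar's conjecture** [La2, §4]. *If $M$ is countable and saturated and $H\le\mathrm{Autf}(M)$ has index $<2^{\aleph_0}$, then $H\ge \mathrm{Autf}_A(M)$ for some finite $A$.*

He had proved it for almost strongly minimal structures [La1].

### New results

We write $G_A$ for the pointwise stabiliser of $A$, and $a\equiv_Aa'$ if $a'\in G_Aa$. We write $AB$ for $A\cup B$, and identify a tuple with its range when convenient.

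**Definition.** Let $G$ be a closed group of permutations of a countable set $M$. An *independence system* for $G$ consists of two things. The first is a $G$-invariant family of finite sets, called *bases*, such that every finite set lies in a base. The second is a $G$-invariant relation $A\perp_CB$, for finite $A,B$ and bases $C$, satisfying:

* **(Mon)** If $A\perp_CB$, $A'\subseteq AC$ and $B'\subseteq BC$, then $A'\perp_CB'$.
* **(Tr)** Let $C\subseteq D$ be bases and $A\perp_DB$. If $D\perp_CB$ or $A\perp_CD$, then $A\perp_CB$.
* **(Ex)** For every finite tuple $a$ and all $B,C$ there is $a'\equiv_Ca$ with $a'\perp_CB$.
* **(Sta)** If $a\equiv_Ca'$, $a\perp_CB$ and $a'\perp_CB$, then $a\equiv_{BC}a'$.
* **(Un)** If $A,B\supseteq C$ are bases and $A\perp_CB$, then $AB$ is a base.

Symmetry is not assumed. The definition includes the local stationary independence relations of Tent and Ziegler [TZ], and Li's asymmetric version, the local *stationary weak independence relations* (SWIRs) [Li, KSW].

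A group is *strongly bounded* if, whenever it is an increasing union of symmetric sets $W_n$ with $W_n^2\subseteq W_{n+1}$, it equals some $W_n$.

**Theorem A.** *Suppose $G$ has an independence system. Then there are continuous homomorphisms $\varphi_1,\dots,\varphi_4:\mathrm{Aut}(\mathbb Q,<)\to G$ such that*
$$\varphi_1(U)\varphi_2(U)\varphi_3(U)\varphi_4(U)$$
*is non-meagre for every identity neighbourhood $U$. Consequently $G$ has the SIP and AC. If $G$ is oligomorphic, it is also strongly bounded.*

**Corollary.** *The automorphism groups of the following structures have the SIP and AC.*

1. *Every Fraïssé limit with a local SWIR. Examples are the random tournament, the ordered random graph, the generic structure with $n$ linear orders, the random poset with or without a generic linear extension, and the ordered rational Urysohn space.*
2. *The uncollapsed ab-initio Hrushovski generics, with rational or irrational coefficients, and Hrushovski's ω-categorical generics obtained by free amalgamation.*

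Part 2 contains the main theorem of [Gh] and answers its questions for these constructions.

The second theorem does not require stationarity. For $G=\mathrm{Aut}(M)$ and finite $A\subseteq M$, let $G^\circ_A$ be the pointwise stabiliser of $\mathrm{acl}^{eq}(A)$.

**Theorem B.** *Let $T$ be a countable complete simple theory with only countably many types over $\mathrm{acl}^{eq}(A)$ for each finite $A$. Let $M$ be its countable saturated model and $G=\mathrm{Aut}(M)$.*

1. *Every subgroup of $G$ of index $<2^{\aleph_0}$ contains some $G_A^\circ$.*
2. *If $\pi$ is a homomorphism from $G$ to a separable topological group, then every identity neighbourhood of the target contains some $\pi(G^\circ_A)$.*
3. *$G$ has the SIP if and only if every profinite group $G_A/G_A^\circ$ has the SIP.*
4. *Lascar's conjecture holds for $M$.*

The hypothesis holds for **every ω-stable theory**, such as differentially closed fields of characteristic zero, and for **every ω-categorical simple theory**. We do not prove Lascar's conjecture for arbitrary theories.

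In both proofs we show that a product of four images of a well-behaved group is non-meagre. The main step is to position two exhaustions of the structure by infinite sets so that their terms are independent over finitely generated sets. Applying Baire category to a product map is familiar from simplicity proofs [La1, TZ]. The use of auxiliary Polish topologies comes from [La1].

## 2. Transferring the SIP and AC

Let $L,G$ be Polish groups. Continuous homomorphisms $\varphi_1,\dots,\varphi_4:L\to G$ *fill* $G$ if $P_U=\varphi_1(U)\cdots\varphi_4(U)$ is non-meagre for every open $U\ni1$. Since $P_U$ is analytic, Pettis's theorem [Ke, 9.9] then shows that $P_UP_U^{-1}$ is an identity neighbourhood.

**Lemma 2.1.** *Suppose $\varphi_1,\dots,\varphi_4:L\to G$ fill $G$. If $L$ has the SIP, or AC, then so does $G$. If $L$ is strongly bounded and $G$ is oligomorphic, then $G$ is strongly bounded.*

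*Proof.* If $H\le G$ has index $<2^{\aleph_0}$, then $U=\bigcap_i\varphi_i^{-1}(H)$ is open, and $H\supseteq P_UP_U^{-1}$.

Let $\pi$ be a homomorphism from $G$ to a separable group, and $O$ a symmetric identity neighbourhood there. Each $\pi\varphi_i$ is continuous, so $\pi(P_UP_U^{-1})\subseteq O^8$ for some $U$. Hence $\pi$ is continuous.

Finally, given a chain $(W_n)$, some $W_n$ contains every $\varphi_i(L)$. So $W_{n+3}$ contains an open subgroup $V$. Oligomorphicity gives $G=VFV$ with $F$ finite. ∎

**Lemma 2.2.** *Let $\chi_1,\dots,\chi_4:L\to G$ be continuous homomorphisms and $e_1,e_2,e_3\in G$. Suppose that*
$$\Phi(h_1,h_2,h_3,h_4)=\chi_1(h_1)\,e_1\,\chi_2(h_2)\,e_2\,\chi_3(h_3)\,e_3\,\chi_4(h_4)$$
*maps every non-empty open subset of $L^4$ to a somewhere dense set. Then suitable conjugates of the $\chi_i$ fill $G$.*

*Proof.* The preimage of a closed nowhere dense set is closed and nowhere dense. By Baire's theorem, $\Phi(U^4)$ is non-meagre for every open $U\ni1$. Moving the $e_i$ to the right replaces the $\chi_i$ by conjugates. ∎

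**Completions.** Let $\Gamma$ be a countable group of permutations of a set $E$. Let $\mathcal I$ be a countable, directed, $\Gamma$-invariant family of subsets covering $E$. Write $\Gamma^{\mathcal I}$ for the group of permutations $h$ of $E$ such that, on each $X\in\mathcal I$, both $h$ and $h^{-1}$ agree with elements of $\Gamma$. Take the pointwise stabilisers of members of $\mathcal I$ as basic identity neighbourhoods.

Acting by composition, $\Gamma^{\mathcal I}$ is the closure of $\Gamma$ in the symmetric group of the countable set $\{\gamma|_X:\gamma\in\Gamma,\ X\in\mathcal I\}$. So it is a Polish group in which $\Gamma$ is dense.

## 3. Proof of Theorem A

We may assume that $\emptyset$ is a base. Indeed, fix a base $C_0$ and pass to the open subgroup $G_{C_0}$. Call $C$ a base if $CC_0$ was one, and use the relation $A\perp_{CC_0}B$.

For infinite sets, $A\perp_CB$ means that the relation holds for all their finite subsets. By (Ex), $A\perp_CB$ whenever $A\subseteq C$.

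The opposite relation, obtained by exchanging $A$ and $B$, is also an independence system. Only (Ex) and (Sta) need comment. Let $g\in G_C$. If $gB\perp_Ca$, then $B\perp_Cg^{-1}a$, which gives (Ex). If $b\perp_Ca$ and $b\perp_Cga$, then (Sta) gives $j\in G_{Ca}$ with $jb=g^{-1}b$. So $gj$ fixes $Cb$ and sends $a$ to $ga$.

Put $Q=\mathrm{Aut}(\mathbb Q,<)$. Let $\Gamma\le Q$ be the countable group of piecewise affine maps with finitely many breakpoints, all rational. Let $\Gamma_s$ consist of its elements fixing $(-\infty,s]$ pointwise.

### 3.1. An action of $Q$ on $M$

The following construction is related to Ehrenfeucht–Mostowski models and to the Katětov towers of [Mü, KSW].

**Lemma 3.1.** *There are a continuous homomorphism $\varphi:Q\to G$ and an increasing family $(N_t)_{t\in\mathbb Q}$ with union $M$ such that:*

*(a) if $C\subseteq N_t$ is a base and $a$ is a finite tuple, there is $a'\equiv_Ca$ with $a'\perp_CN_t$;*

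*(b) if $s<t$, and $C\subseteq N_t$ and $A\subseteq M$ are finite, there is $v\in\Gamma_s$ with $\varphi(v)\in G_C$ and $\varphi(v)A\subseteq N_t$.*

*Proof.* A *label* is the $G$-orbit of a pair $(c,a)$ of finite tuples such that $c$ and $ca$ are bases. There are countably many labels.

Define *blocks* recursively. A block is a triple $\beta=(t,\lambda,x)$, where $t\in\mathbb Q$ is its *time*, $\lambda=G(c,a)$ is a label, and $x$ is a $|c|$-tuple of names of blocks of time $<t$. The *names* of $\beta$ are the pairs $(\beta,i)$ for $1\le i\le|a|$. The recursion starts with the labels for which $c$ is empty.

The group $Q$ acts on the countable set of blocks by moving all the times that occur in them. Only finitely many times occur in a block. Two blocks in the same orbit with the same set of times are equal.

Number the orbits. Order the blocks first by time, then by orbit number, and then lexicographically by the increasing list of times occurring in them. This is a $Q$-invariant linear order $\prec$.

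A finite set $S$ of blocks is *closed* if, whenever $(t,\lambda,x)\in S$, the names in $x$ belong to blocks in $S$. A *realisation* of a closed set $S$ is a map $\rho$ from its names to $M$ such that, for each $\beta=(t,\lambda,x)\in S$,
$$(\rho x,\rho\beta)\in\lambda,\qquad \rho\beta\perp_{\rho x}\ \bigcup\{\rho\alpha:\alpha\in S,\ \alpha\prec\beta\}.$$
Here $\rho\beta$ is the tuple of values of the names of $\beta$. We do not require $\rho$ to be injective.

By (Mon), realisations restrict to realisations of closed subsets. Call a block *valid* if the least closed set containing it has a realisation. Validity is $Q$-invariant, and all blocks in that closed set are then valid.

We make three claims about a closed set $S$.

1. Any two realisations of $S$ differ by an element of $G$.
2. The range of a realisation of $S$ is a base.
3. If all blocks in $S$ are valid, then $S$ has a realisation.

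To prove them by induction, remove the largest block $\beta=(t,\lambda,x)$. The remaining set $S'$ is closed. Claim 1 follows from (Sta), and claim 2 from (Mon) and (Un). For claim 3, take a realisation $\rho$ of $S'$. Validity of $\beta$ and claim 1 show that $(\rho x,a)\in\lambda$ for some $a$. Now choose $\rho\beta$ by (Ex).

By claims 1 and 3, a realisation extends to any larger closed set of valid blocks. So there is a map $\rho$ on the names of all valid blocks which realises every closed set of valid blocks. Let $E$ be its range, and let $N_t$ be the set of values of names of valid blocks of time $<t$.

Let $C\subseteq N_t$ be a base, say $C=\rho x$ with the names in $x$ of time $<t$. Given a tuple $a$ in $M$, lengthen it so that $Ca$ is a base. The block $\beta=(t,G(\rho x,a),x)$ is valid by (Ex). Every block of time $<t$ precedes it, so
$$\rho\beta\subseteq E,\qquad \rho\beta\equiv_Ca,\qquad \rho\beta\perp_CN_t. \tag{1}$$

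By claim 2, every finite subset of $E$ lies in a base contained in $E$. With (1), a back-and-forth argument gives a bijection $E\to M$ that agrees with an element of $G$ on each finite set. Composing $\rho$ with it, we may assume $E=M$. Now (1) gives (a).

For $q\in Q$, both $\rho$ and $\rho\circ q$ realise every closed set of valid blocks. By claim 1, the rule $\varphi(q)(\rho x)=\rho(qx)$ is well defined and agrees with an element of $G$ on each finite set. Its inverse is $\varphi(q^{-1})$, and $G$ is closed, so $\varphi(q)\in G$. The homomorphism $\varphi$ is continuous because each name involves finitely many times.

For (b), choose $s'\in[s,t)$ so that the elements of $C$ have names of time $\le s'$. Choose $r\ge t$ with $A\subseteq N_r$. Any $v\in\Gamma_{s'}$ with $v(r)=t$ works. ∎

Fix $\varphi$ and $(N_t)$. Apply the lemma also to the opposite relation, obtaining $\psi:Q\to G$ and sets $(R_t)$. These satisfy (b), and they satisfy (a) with the conclusion $R_t\perp_Ca'$.

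### 3.2. A generic element

**Lemma 3.2.** *Comeagre many $k\in G$ have the following property.*

*(†) Let $s<t$, and let $D$ be a base with $D\cup kD\subseteq N_t$. If $b,b'$ are finite tuples with $b\perp_DN_t$, $b'\perp_{kD}N_t$ and $kb\equiv_{kD}b'$, then $b'\in\varphi(\Gamma_s)\,k\,\varphi(\Gamma_s)\,b$.*

*Proof.* Fix $s<t$ and enumerations $d,d'$ of bases in $N_t$. Fix tuples $b\perp_dN_t$ and $b'\perp_{d'}N_t$ with $db\equiv_\emptyset d'b'$. There are countably many such choices. So it suffices to show that the open set
$$\{k: kd\ne d'\ \text{ or }\ b'\in\varphi(\Gamma_s)k\varphi(\Gamma_s)b\}$$
is dense.

Suppose $k_0d=d'$, and let $B$ be finite. By Lemma 3.1(b) there are $v,v'\in\varphi(\Gamma_s)$, fixing $d$ and $d'$ respectively, with $vB\subseteq N_t$ and $v'k_0B\subseteq N_t$. By invariance,
$$k_0v^{-1}b\perp_{d'}k_0B,\qquad v'^{-1}b'\perp_{d'}k_0B.$$
These two tuples are conjugate over $d'$. By (Sta), some $j\in G_{k_0B}$ sends the first to the second. Then $k=jk_0$ agrees with $k_0$ on $B$, and $v'kv^{-1}b=b'$. ∎

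Since $\Gamma$ is countable, we can fix $m\in G$ such that every member of the countable set $K=\varphi(\Gamma)\,m\,\varphi(\Gamma)$ satisfies (†).

### 3.3. Making the two exhaustions independent

For a base $D$, say that $(D,t)$ is *good for* $f\in G$ if
$$D\subseteq fR_t\cap N_t\qquad\text{and}\qquad fR_t\perp_DN_t.$$

**Lemma 3.3.** *There are $f,f'\in G$ such that, for all $k\in K$ and $s\in\mathbb Q$, there are $t>s$ and a base $D$ with $(D,t)$ good for $f$ and $(kD,t)$ good for $f'$.*

*Proof.* A *state* is a pair $(\theta,t)$, where $\theta:C\to D$ is a bijection between bases induced by an element of $G$, with $C\subseteq R_t$ and $D\subseteq N_t$. A *successor* of it is a state $(\theta^+:C^+\to D^+,\,t^+)$ with $\theta^+\supseteq\theta$ and $t^+\ge t$, such that
$$\text{(F)}\quad D^+\perp_DN_t\qquad\text{or}\qquad\text{(B)}\quad R_t\perp_CC^+.$$

By Lemma 3.1(a), we can prescribe any base $C^+\supseteq C$ and find a successor satisfying (F). By the version for $(R_t)$, we can instead prescribe any base $D^+\supseteq D$ and satisfy (B). In both cases any sufficiently large $t^+$ will do.

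Suppose that $(\theta_n:C_n\to D_n,\,t_n)$ is a sequence of successive states whose domains and ranges exhaust $M$. Then $f=\bigcup_n\theta_n\in G$. We claim that every $(D_n,t_n)$ is good for $f$.

Let $A\subseteq fR_{t_n}$ and $B\subseteq N_{t_n}$ be finite. For large $j$ we have $A\subseteq D_j$, and so $A\perp_{D_j}B$. Now suppose that $j\ge n$ and $A\perp_{D_{j+1}}B$. If step $j$ satisfies (F), then $D_{j+1}\perp_{D_j}B$. If it satisfies (B), then applying $f$ gives $A\perp_{D_j}D_{j+1}$. In either case (Tr) gives $A\perp_{D_j}B$. Downward induction yields $A\perp_{D_n}B$, proving the claim.

Build two such sequences simultaneously, for $f$ and $f'$, starting from the empty map. Use infinitely many stages to exhaust the domains and ranges. Devote one further stage to each pair $(k,s)$. If the current ranges at that stage are $D_n$ and $D'_n$, choose a base $D\supseteq D_n\cup k^{-1}D'_n$. Then take successors with ranges $D$ and $kD$, and with the same sufficiently large $t>s$. ∎

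### 3.4. The product map

Let $\Lambda=\Gamma^{\mathcal I}$, where $\mathcal I$ consists of the rays $(-\infty,s]$ for $s\in\mathbb Q$. This is a subgroup of $Q$, and its inclusion in $Q$ is continuous. Define $\Phi:\Lambda^4\to G$ by
$$\Phi(h_1,h_2,h_3,h_4)=\psi(h_1)\,f'^{-1}\,\varphi(h_2)\,m\,\varphi(h_3)\,f\,\psi(h_4).$$

Every non-empty open subset of $\Lambda^4$ contains a set $\gamma_1\Gamma_s\times\Gamma_s\gamma_2\times\gamma_3\Gamma_s\times\Gamma_s\gamma_4$ with $\gamma_i\in\Gamma$. Its image therefore contains a two-sided translate of
$$W=\psi(\Gamma_s)\,f'^{-1}\,\varphi(\Gamma_s)\,k\,\varphi(\Gamma_s)\,f\,\psi(\Gamma_s),$$
where $k=\varphi(\gamma_2)m\varphi(\gamma_3)\in K$.

Take $D$ and $t$ from Lemma 3.3, and put $C=f^{-1}D$. We show that $\overline W$ contains every $g\in G$ that agrees with $f'^{-1}kf$ on $C$.

Let $a$ be a finite tuple. Both $C$ and $gC=f'^{-1}kD$ lie in $R_t$. By Lemma 3.1(b) there are $u,u'\in\psi(\Gamma_s)$, fixing $C$ and $gC$ pointwise respectively, with $ua\subseteq R_t$ and $u'ga\subseteq R_t$. Put
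$$b=fua,\qquad b'=f'u'ga.$$
Goodness gives $b\perp_DN_t$ and $b'\perp_{kD}N_t$. The element $f'u'gu^{-1}f^{-1}$ agrees with $k$ on $D$ and sends $b$ to $b'$. Hence $kb\equiv_{kD}b'$.

By (†), $b'\in\varphi(\Gamma_s)k\varphi(\Gamma_s)b$. Therefore $ga=u'^{-1}f'^{-1}b'\in Wa$. Since $a$ was arbitrary, $g\in\overline W$.

Thus $W$ is somewhere dense. By Lemma 2.2, conjugates of $\psi,\varphi,\varphi,\psi$ fill $G$ as homomorphisms on $\Lambda$. They also fill $G$ as homomorphisms on $Q$, since each identity neighbourhood of $Q$ contains one of $\Lambda$.

The group $Q$ has the SIP [Tr], has AC [RS], and is strongly bounded [DH]. Lemma 2.1 completes the proof of Theorem A. ∎

## 4. Proof of the Corollary

**SWIRs.** A local SWIR on a Fraïssé limit is an invariant relation on non-empty finitely generated substructures. It satisfies existence, stationarity, monotonicity and transitivity on both sides [KSW, §2]. Take all non-empty finite sets as bases, and let $A\perp_CB$ mean that $\langle AC\rangle$ is independent from $\langle BC\rangle$ over $\langle C\rangle$. This is an independence system, with (Un) trivial.

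The listed examples have local SWIRs by [KSW]. For the random tournament, $A\perp_CB$ says that $A\cap B\subseteq C$ and that $a\to b$ for all $a\in A\setminus C$ and $b\in B\setminus C$.

**Hrushovski generics.** We use the following standard properties of the generic $M$ of the class $(\mathcal K,\le)$; see [Wa, Ev].

* Each finite $A\subseteq M$ lies in a least finite closed set $\mathrm{cl}(A)$. A subset $A$ of a finite closed set $B$ is closed exactly when $A\le B$.
* Isomorphisms between finite closed sets extend to automorphisms. If $A$ is closed and $A\le B\in\mathcal K$, then $B$ embeds over $A$ with closed image.
* If $C\le A$ and $C\le B$, then the free amalgam $A\otimes_CB$ lies in $\mathcal K$, and $A,B\le A\otimes_CB$.

Take the finite closed sets as bases. Let $A\perp_CB$ mean that $\mathrm{cl}(AC)\cup\mathrm{cl}(BC)$ is closed and is the free amalgam of these two sets over $C$. This relation is symmetric. The properties above give (Ex), (Sta) and (Un) directly.

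For (Mon), let $A,B\supseteq C$ be closed and independent over $C$, and let $C\le A'\le A$. Then $A'\le A'B$ and $AB=A\otimes_{A'}(A'B)$. So $A'B\le AB$, and hence $A'\perp_CB$.

For (Tr), suppose $A\perp_CD$ and $A\perp_DB$. Put $A_1=\mathrm{cl}(AC)$ and $B_1=\mathrm{cl}(BD)$. Then $\mathrm{cl}(AD)=A_1\otimes_CD$. So the set
$$(A_1\otimes_CD)\otimes_DB_1=A_1\otimes_CB_1$$
is closed, and (Mon) gives $A\perp_CB$. Theorem A now applies. ∎

## 5. Proof of Theorem B

### 5.1. Locally generic tuples

Call a finite tuple in a Polish group *generic* if its orbit under simultaneous conjugation is non-meagre. The next lemma is the argument of [HHLS, KR]. We include it because we need it for non-meagre orbits rather than comeagre ones.

**Lemma 5.1.** *If comeagre many $n$-tuples of a Polish group $L$ are generic for every $n$, then $L$ has the SIP and AC.*

*Proof.* Suppose $\bar x\in L^n$ is generic and $S\subseteq L^{n+1}$ is invariant and meagre. Then the section $S_{\bar x}$ is meagre. Indeed, by the Kuratowski–Ulam theorem the tuples with meagre section form a comeagre invariant set, which must contain $\bar x$. This has two consequences.

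First, $(\bar x,y)$ is generic for comeagre many $y$.

Second, suppose $(\bar x,y)$ is generic. Its orbit is comeagre in an invariant open set containing it. Taking sections, the orbit of $y$ under the centraliser $Z(\bar x)$ is non-meagre. Countably many translates of any identity neighbourhood cover $Z(\bar x)$. So for every open $V\ni1$, the analytic set $\{c^{-1}yc:c\in V\cap Z(\bar x)\}$ is comeagre in some non-empty open set.

Now let $W\ni1$ be a symmetric set such that every family $(h_\alpha)_{\alpha\in2^\omega}$ has $h_\alpha^{-1}h_\beta\in W$ for some $\alpha\ne\beta$. Subgroups of index $<2^{\aleph_0}$ have this property. So do preimages of symmetric identity neighbourhoods under homomorphisms to separable groups. It therefore suffices to show that $W^6$ is an identity neighbourhood. By Pettis's theorem, this follows if $W^3$ is comeagre in some non-empty open set.

Suppose it is not. By Mycielski's theorem [Ke, 19.1], $W$ is non-meagre. For $s\in2^{<\omega}$ we choose $h_s\in L$ and a generic tuple $\bar x_s$, starting with $1$ and the empty tuple.

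Given these, choose $y_s\in h_sWh_s^{-1}$ with $(\bar x_s,y_s)$ generic. Then choose $c\in Z(\bar x_s)$ with $c^{-1}y_sc\notin h_sW^3h_s^{-1}$, and with $ch_s$ within $2^{-|s|}$ of $h_s$ in a fixed complete metric. Put
$$h_{s0}=h_s,\qquad h_{s1}=ch_s,\qquad \bar x_{s0}=\bar x_{s1}=(\bar x_s,y_s).$$

Let $h_\alpha=\lim_n h_{\alpha|n}$. All later factors $c$ centralise $y_s$. So if $\alpha\supset s0$ and $\beta\supset s1$, then $h_\alpha^{-1}y_sh_\alpha\in W$ and $h_\beta^{-1}y_sh_\beta\notin W^3$. Hence $h_\alpha^{-1}h_\beta\notin W$, contradicting the choice of $W$. ∎

### 5.2. Two auxiliary groups

Work in $T^{eq}$. From now on, $\perp$ is non-forking independence, $\equiv_X$ is equality of types over $X$, and a *base* is a set $\mathrm{acl}(A)$ with $A$ finite. Besides the usual forking calculus we use the following.

**Independence theorem.** *Let $C\subseteq P\cap P'$ be a base. Suppose $P\perp_CP'$, $a\perp_CP$, $a'\perp_CP'$ and $a\equiv_Ca'$. Then there is $a''\perp_CPP'$ with $a''\equiv_Pa$ and $a''\equiv_{P'}a'$.*

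Kim and Pillay [KP] prove this for Lascar strong types. Our theory is small and simple, so these coincide with strong types by Kim [Ki]. The statement extends to infinite tuples by compactness.

By hypothesis, a union of a chain gives a countable model realising all types over its bases. That model is saturated, so it is isomorphic to $M$. Thus an elementary map from a base into $M$ extends to any larger base. In particular, elementary maps between bases of $M$ extend to automorphisms.

Fix any family $(g_A)$ with $g_A\in G_A^\circ$, indexed by the finite subsets of $M$. Let $\mathbb U\succ M$ be $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous. Let $\mathfrak N$ be a countable elementary submodel of a sufficiently large $(H(\chi),\in)$, with $T,M,\mathbb U,(g_A)\in\mathfrak N$. Put
$$E=\mathbb U\cap\mathfrak N,\qquad \Gamma=\mathrm{Aut}(\mathbb U)\cap\mathfrak N.$$
Then $M\prec E\prec\mathbb U$, and the countable group $\Gamma$ acts faithfully on $E$.

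Let $\mathcal I$ be the family of countable subsets of $\mathbb U$ that belong to $\mathfrak N$. These are subsets of $E$. Let $\mathcal B\subseteq\mathcal I$ be the family of bases of $E$. Define
$$\Lambda=\Gamma^{\mathcal I},\qquad \widehat G=\Gamma^{\mathcal B}.$$
Both are Polish groups of automorphisms of $E$, and the inclusion $\Lambda\to\widehat G$ is continuous.

By elementarity, applications of non-forking extension and the independence theorem to data in $\mathfrak N$ have witnesses in $\mathfrak N$. Also, for countable tuples $a,a'\in\mathfrak N$ and $X\in\mathcal I$, we have $a\equiv_Xa'$ exactly when $a'\in\Gamma_Xa$.

The next lemma follows the use of existentially closed automorphisms in [LS].

**Lemma 5.2.** *$\Lambda$ has the SIP and AC.*

*Proof.* Fix $n$. A *system* is a countable model of $T$ with $n$ automorphisms. Embeddings of systems are elementary embeddings commuting with the automorphisms. After Morleyising $T$, the systems are the countable models of a $\forall\exists$ theory. Hence each system extends to an existentially closed (e.c.) one, and any two extensions of an e.c. system amalgamate over it [Ho, Ch. 8].

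Consider the systems $(N,\bar\sigma)\in\mathfrak N$ with $N\prec\mathbb U$. The sets
$$[N,\bar\sigma]=\{\bar h\in\Lambda^n:\bar h\supseteq\bar\sigma\}$$
are non-empty and clopen. By Löwenheim–Skolem and elementarity, every non-empty open set contains one for which the system is e.c. and $N$ includes any prescribed member of $\mathcal I$.

Call $\bar h$ *rich* if the following hold for these systems.

1. Every $X\in\mathcal I$ lies in an e.c. system that $\bar h$ extends.
2. If $\bar h$ extends an e.c. system $(N,\bar\sigma)$, and $(N',\bar\sigma')\supseteq(N,\bar\sigma)$, then $\bar h\supseteq\gamma\bar\sigma'\gamma^{-1}$ for some $\gamma\in\Gamma_N$.

These are countably many open conditions. Those in 1 are dense by the previous paragraph, and those in 2 are dense by amalgamation over $(N,\bar\sigma)$. So the rich tuples are comeagre.

Two rich tuples extending the same e.c. system are conjugate in $\Lambda$. Indeed, 1 and 2 give a back-and-forth between their e.c. subsystems, through isomorphisms belonging to $\mathfrak N$. Thus every rich tuple is generic, and Lemma 5.1 applies. ∎

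### 5.3. Four conjugates of $\Lambda$ fill $\widehat G$

**Proposition 5.3.** *There are $f_1,f_2,f_3\in\widehat G$ such that, for all $k_1,k_2\in\Gamma$ and $Z\in\mathcal I$, the set*
$$W=\Gamma_Z\,f_3\,k_2\Gamma_Z\,f_2\,k_1\Gamma_Z\,f_1\,\Gamma_Z$$
*is somewhere dense in $\widehat G$.*

*Proof.* A *condition* is a quadruple $p=(\gamma,X,Y,D)$ with $\gamma\in\Gamma$, $X,Y\in\mathcal I$ and $D\in\mathcal B$, such that
$$D\subseteq\gamma X\cap Y,\qquad \gamma X\perp_DY.$$
We always write $C=\gamma^{-1}D$. An example has $\gamma=1$ and $X=Y=D=\mathrm{acl}(\emptyset)$.

A condition $p'$ *extends* $p$ if $X\subseteq X'$, $Y\subseteq Y'$, $D\subseteq D'$ and $\gamma'\in\Gamma_Y\gamma\Gamma_X$. This relation is transitive, and it implies $\gamma|_C\subseteq\gamma'|_{C'}$.

In this proof, a *tuple* is an enumeration in $\mathfrak N$ of a member of $\mathcal B$. A tuple $a$ is *admissible* for $p$ if
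$$\gamma a\perp_{\gamma X}Y\qquad\text{or}\qquad\gamma a\perp_Y\gamma X.$$

*Step 1: three ways to extend a condition.*

(i) *We can enlarge $X,Y$ to any prescribed $X',Y'\in\mathcal I$, keeping $C$ and $D$.*

Choose $w\in\Gamma_X$ with $\gamma wX'\perp_{\gamma X}Y$. Then choose $u\in\Gamma_Y$ with $u\gamma wX'\perp_YY'$. Transitivity gives $u\gamma wX'\perp_DY'$.

(ii) *If $a$ is admissible, we can enlarge $C$ to $C'=\mathrm{acl}(Ca)$, keeping $\gamma$.*

Put $D'=\gamma C'$, $X'=XC'$ and $Y'=YD'$. By transitivity, either $\gamma(Xa)\perp_DY$ or $\gamma X\perp_D(Y\cup\gamma a)$. In both cases $\gamma X'\perp_{D'}Y'$.

Tuples contained in $X$ or in $\gamma^{-1}Y$ are admissible. So (i) and (ii) let us enlarge either $C$ or $D$ to any prescribed larger base.

(iii) *Suppose $p'$ extends $p$ and $a$ is admissible for $p$. Then there are an extension $p''$ of $p'$, and $u\in\Gamma_Y$, $w\in\Gamma_X$, with $wa\subseteq C''$ and $u\gamma''wa=\gamma a$.*

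Write $\gamma=u_0\gamma'w_0$ with $u_0\in\Gamma_Y$ and $w_0\in\Gamma_X$. Put $b=\gamma'w_0a$. Then $b\perp_{\gamma'X}Y$ or $b\perp_Y\gamma'X$. Choose $\sigma\in\Gamma$ fixing $\gamma'X\cup Y$ pointwise, with
$$\sigma b\perp_{\gamma'X\cup Y}(\gamma'X'\cup Y').$$
By transitivity and base monotonicity, $\sigma b\perp_{\gamma'X'}Y'$ or $\sigma b\perp_{Y'}\gamma'X'$. Put $w=\gamma'^{-1}\sigma\gamma'w_0$ and $u=u_0\sigma^{-1}$. Then $\gamma'wa=\sigma b$, so $wa$ is admissible for $p'$, and $u\gamma'wa=\gamma a$. Apply (ii) to $wa$.

*Step 2: construction of the $f_i$.*

Build three sequences of conditions simultaneously, each condition extending its predecessor. There are countably many tasks, of three kinds.

First, make the bases $C$ and $D$ exhaust $E$ in each sequence. The maps $\gamma|_C$ in the $i$th sequence then have a union $f_i\in\widehat G$.

Second, apply (iii) to every condition that appears and every tuple admissible for it. This ensures that, for each condition $(\gamma,X,Y,D)$ in the $i$th sequence,
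$$\gamma a\in\Gamma_Y\,f_i\,\Gamma_X\,a\qquad\text{for all admissible }a. \tag{2}$$

Third, for each $(k_1,k_2,Z)$, arrange that at some stage the current conditions $p_i=(\gamma_i,X_i,Y_i,D_i)$ satisfy
$$Z\subseteq X_i\cap Y_i\quad(i=1,2,3),\qquad k_iD_i=C_{i+1},\quad k_iY_i=X_{i+1}\quad(i=1,2). \tag{3}$$
To do this, extend $p_2$ until $C_2\supseteq k_1D_1$ and $D_2\supseteq k_2^{-1}C_3$. Next enlarge $D_1$ to $k_1^{-1}C_2$, and $C_3$ to $k_2D_2$. Finally use (i), which does not change the bases.

*Step 3: density.*

Fix $k_1,k_2,Z$ and conditions satisfying (3). Put $k_3=1$ and $X_4=Y_3$. Define
$$\delta_1=1,\qquad\delta_{i+1}=k_i\gamma_i\delta_i,\qquad P_i=\delta_i^{-1}X_i.$$
For $i\le3$, the map $\gamma_i\delta_i$ sends $(P_i,P_{i+1},C_1)$ to $(\gamma_iX_i,Y_i,D_i)$. So $C_1$ lies in every $P_i$, and $P_i\perp_{C_1}P_{i+1}$.

Let $g\in\Gamma_{C_1}$, let $a_0$ be a tuple, and put $a_4=ga_0$. Choose $a_1,a_3$ with
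$$a_1\equiv_{P_1}a_0,\quad a_1\perp_{P_1}P_2,\qquad a_3\equiv_{P_4}a_4,\quad a_3\perp_{P_4}P_3.$$
By transitivity, $a_1\perp_{C_1}P_2$ and $a_3\perp_{C_1}P_3$. Also $a_1\equiv_{C_1}a_3$. The independence theorem gives $a_2\perp_{C_1}P_2P_3$ with $a_2\equiv_{P_2}a_1$ and $a_2\equiv_{P_3}a_3$.

Thus $\delta_ia_i\in\Gamma_{X_i}\delta_ia_{i-1}$ for $1\le i\le4$, and $\delta_ia_i$ is admissible for $p_i$ for $1\le i\le3$. By (2),
$$\delta_{i+1}a_i\in k_i\Gamma_{Y_i}\,f_i\,\Gamma_{X_i}\,\delta_ia_{i-1}\qquad(i=1,2,3).$$
Combining these, and using $\Gamma_{X_{i+1}}k_i=k_i\Gamma_{Y_i}$, we obtain
$$\delta_4ga_0\in\Gamma_{Y_3}f_3\,k_2\Gamma_{Y_2}f_2\,k_1\Gamma_{Y_1}f_1\,\Gamma_{X_1}a_0\subseteq Wa_0.$$
Since $a_0$ was arbitrary, $\delta_4g\in\overline W$. So $\overline W$ contains $\delta_4\Gamma_{C_1}$, and hence its closure, the open set $\delta_4\widehat G_{C_1}$. ∎

Consider the map $\Lambda^4\to\widehat G$ given by $(h_1,\dots,h_4)\mapsto h_1f_3h_2f_2h_3f_1h_4$. The image of any non-empty open set contains a two-sided translate of a set $W$ as in the proposition. By Lemma 2.2, four conjugates of the inclusion of $\Lambda$ fill $\widehat G$. By Lemmas 2.1 and 5.2, **$\widehat G$ has the SIP and AC.**

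### 5.4. Returning to $M$

The elementary maps in $\mathfrak N$ from bases of $M$ onto bases of $E$ form a back-and-forth system. This follows from elementarity and the saturation of $M$ over its bases. So there is an isomorphism $j:M\to E$ whose restriction to every base belongs to $\mathfrak N$.

Each $jg_Aj^{-1}$ then lies in $\widehat G$ and fixes $j(\mathrm{acl}(A))$ pointwise. Hence
$$\text{every identity neighbourhood of }\widehat G\text{ contains some }jg_Aj^{-1}. \tag{4}$$
Recall that the family $(g_A)$ was arbitrary.

*Part 1.* Suppose $H\le G$ has index $<2^{\aleph_0}$ and contains no $G^\circ_A$. Choose $g_A\in G_A^\circ\setminus H$ for every $A$, and carry out the construction. The subgroup $jHj^{-1}\cap\widehat G$ is open by the SIP of $\widehat G$. This contradicts (4).

*Part 2.* If the assertion fails for a neighbourhood $O$, choose $g_A\in G^\circ_A$ with $\pi(g_A)\notin O$. The homomorphism $h\mapsto\pi(j^{-1}hj)$ is continuous on $\widehat G$. This again contradicts (4).

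*Part 3.* Restriction maps $G_A$ continuously onto the profinite group of elementary permutations of $\mathrm{acl}(A)$ over $A$, with kernel $G^\circ_A$. This map is open, by the open mapping theorem. The SIP passes to open subgroups and to such quotients, which gives one direction. Conversely, a subgroup $H$ of small index contains some $G_A^\circ$ by part 1. If $G_A/G_A^\circ$ has the SIP, then $H\cap G_A$ is open.

*Part 4.* We first check that $\mathrm{Autf}(M)=G^\circ_\emptyset$. The inclusion from left to right is clear.

The subgroup $\Lambda_M$ is open in $\Lambda$, and each of its conjugates in $\widehat G$ fixes an elementary submodel of $E$. Since conjugates of $\Lambda$ fill $\widehat G$, the subgroup $\mathrm{Autf}(E)\cap\widehat G$ is open. As in part 1, it follows that $\mathrm{Autf}(M)$ contains some $G^\circ_A$. Let $a$ enumerate $\mathrm{acl}(A)$. By normality, $\mathrm{Autf}(M)$ contains $G_{a'}$ for every conjugate $a'$ of $a$.

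If $b,b'$ are independent realisations in $M$ of the strong type of $a$, the independence theorem gives a conjugate $a'$ of $a$ in $M$ with $a'b\equiv a'b'$. So $b'\in\mathrm{Autf}(M)b$. For any two realisations there is a third independent from both. Thus $\mathrm{Autf}(M)$ is transitive on $G^\circ_\emptyset a$ and contains $G_a$. It therefore equals $G^\circ_\emptyset$.

Now name the elements of $\mathrm{acl}(\emptyset)$ by constants. The resulting theory satisfies the same hypotheses, and the expansion of $M$ is its countable saturated model, with automorphism group $\mathrm{Autf}(M)$. By part 1, every subgroup of index $<2^{\aleph_0}$ in $\mathrm{Autf}(M)$ contains some $G_A^\circ$, and hence contains $\mathrm{Autf}_A(M)$. This proves Theorem B. ∎
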